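\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm, enumitem, hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf{1}}

\title[The stationary state of activated random walk is critical]{The stationary state of activated random walk is a critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the stationary distribution of driven-dissipative activated random walk on boxes in $\Z^d$. For every $d\ge 2$ and every sleep rate, we show that the free energy of the number of sleeping particles exists and is not analytic at zero tilt, the point that the dynamics selects. Consequently, Lee--Yang zeros accumulate at fugacity one, and the truncated correlation functions do not satisfy an exponential tree-decay bound. The proof extends the purgatory construction of Junge, Kaufman, and Meisel from the complete graph to the lattice.
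\end{abstract}

\maketitle

\section{Introduction}

Self-organized criticality is the proposal that a slowly driven system can bring itself to a critical point with no tuning of parameters \cite{BTW}. Activated random walk (ARW) is a leading test case \cite{Rolla,LS}. Active particles jump at rate $1$ to a uniformly chosen neighbor in $\Z^d$. An active particle that is alone at its site falls asleep at rate $\lambda\in(0,\infty)$, and it wakes when another particle arrives. We write $p:=\lambda/(1+\lambda)$.

In \emph{driven-dissipative} ARW on a finite set $U\subset\Z^d$, particles are removed when they leave $U$. Each step adds one active particle and runs the dynamics until all remaining particles are asleep. Levine and Liang showed that the stationary distribution $\pi_U$ is the law of the stabilization of one active particle per site \cite{LL}. Let $\eta_U\in\{0,1\}^U$ have law $\pi_U$, and let $S_U$ be its number of particles.

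The theory predicts that $\pi_U$ is critical. In dimension one, its density is known to converge to the threshold of the conservative model \cite{HJJ,Forien}, and its avalanches have heavy tails \cite{JJM}. These results do not say whether $\pi_U$ is critical as a random field. Indeed, for totally directed walks the stationary density also equals the threshold, yet the stationary distribution is a product measure. Forien \cite[Section 1]{Forien} singles out the open question of whether the lattice stationary state is truly critical, with correlations that have no characteristic scale. See also \cite{LS,HJJM}. We prove that it is critical in the sense of Yang and Lee \cite{YL} in every dimension $d\ge2$.

\subsection{Results}
Let $\Lambda_L:=\{1,\dots,L-1\}^d$ and $S_L:=S_{\Lambda_L}$. Define the \emph{free energy}
\[
f_L(\theta):=L^{-d}\log\E\, e^{\theta S_L},\qquad f(\theta):=\lim_{L\to\infty}f_L(\theta).
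\]
The tilt $\theta$ plays the role of a chemical potential, and the stationary state is the point $\theta=0$. Appendix~\ref{sec:notation} collects our notation.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $\lambda\in(0,\infty)$. The limit $f$ exists on $[-1,1]$ and is not analytic at $\theta=0$.
\end{theorem}

Our second result translates this into zeros and correlations. Let $\kappa_L(x_1,\dots,x_k)$ be the joint cumulant, or truncated correlation function, of the occupation variables at $x_1,\dots,x_k$ under $\pi_{\Lambda_L}$.

\begin{theorem}\label{thm:corr}
Let $d\ge2$ and $\lambda\in(0,\infty)$. Fix $\varepsilon>0$ and $K<\infty$. The following hold for all large $L$.
\begin{enumerate}[label=(\alph*)]
\item The polynomial $\E\, z^{S_L}$ has a complex zero with $|z-1|<\varepsilon$.
\item For some $k\ge1$,
\[
\max_{x_1\in\Lambda_L}\ \sum_{x_2,\dots,x_k\in\Lambda_L}|\kappa_L(x_1,\dots,x_k)|>K^k\,k!.
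\]
\end{enumerate}
\end{theorem}

\subsection{Discussion}
A standard way to say that a lattice field has a finite correlation length is the tree-decay bound \cite{DIS}
\begin{equation}\label{eq:tree}
|\kappa_L(x_1,\dots,x_k)|\le C^k\sum_{\mathcal T}\prod_{\{i,j\}\in\mathcal T}J(x_i-x_j),\qquad J(x)=e^{-|x|/\xi}.
\end{equation}
Here $\mathcal T$ ranges over the trees on $\{1,\dots,k\}$, and $C,\xi$ do not depend on $k$ or $L$. There are $k^{k-2}\le e^kk!$ such trees. So Theorem~\ref{thm:corr}(b) rules out \eqref{eq:tree} for every $\xi$, and even for every summable $J$. It also shows that the fields $\eta_{\Lambda_L}$ do not have a bounded range of dependence, since that would bound the cumulants of $S_L$ as in \cite[Chapter 9]{FMN}.

In an equilibrium model, a parameter must be tuned to reach a singularity of the free energy. Theorem~\ref{thm:main} says that ARW sits at one for every value of $\lambda$. By contrast, a product measure has an analytic free energy.

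Physicists also predict that the two-point function decays as a power law. We do not prove this. Our theorems concern the correlation functions of all orders together and give no lower bound at a fixed order.

\subsection{Proof overviews}
Junge, Kaufman, and Meisel \cite{JKM} analyze ARW on the complete graph by holding particles at a \emph{purgatory} vertex. The remaining system is then stationary after any fixed number of releases from purgatory. The true final state is one of these stationary states, and a union bound over the number of releases controls it. We use a set $\Gamma$ of lattice sites as purgatory. The number of releases becomes a vector, and the union bound costs a polynomial factor per site of $\Gamma$.

\begin{proposition}\label{prop:purg}
Let $U\subset V\subset\Lambda_L$ with $L\ge2$, and let $\Gamma:=V\setminus U$.
\begin{enumerate}[label=(\alph*)]
\item For $\phi\colon V\to[-1,1]$, we have $\E\, e^{\ip{\phi}{\eta_V}}\le L^{C(|\Gamma|+1)}\,\E\, e^{\ip{\phi}{\eta_U}}$.
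\item For $\theta\in[0,1]$, we have $\E\, e^{\theta S_U}\le L^{C|\Gamma|}\,\E\, e^{\theta S_V}$.
\end{enumerate}
\end{proposition}

This gives the existence of $f$. The singularity comes from the different behavior of $f$ on the two sides of $0$.

\begin{proposition}\label{prop:left}
Let $d\ge1$. If $f$ is analytic at $0$, then $f$ is affine near $0$.
\end{proposition}

\begin{proposition}\label{prop:right}
Let $d\ge2$. There is no $\theta_0>0$ such that $f$ is affine on $[0,\theta_0]$.
\end{proposition}

For Proposition~\ref{prop:left}, we take $\Gamma$ to be a grid that cuts the box into small blocks. If $f$ were analytic and not affine, then a small uniform deficit of particles would cost a definite amount $I$ per site. We stop the stabilization at the first moment when the deficit is visible from some half of the blocks. Each block feels a deficit far beyond its own boundary, so this already costs strictly more than $I/2$ per site. At least half of the blocks are then resampled, and they must pay $I/2$ again. The total exceeds $I$.

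For Proposition~\ref{prop:right}, we take $\Gamma$ to be a sparse sublattice. If $f$ were affine on $[0,\theta_0]$, then tilting by $e^{\theta S}$ would cost very little entropy and would leave the odometer predictable. A Russo formula shows that the tilt must nevertheless create many extra sleep instructions near the predicted odometer. There is not enough entropy to pay for them.

\subsection{Comparison to earlier work}
The purgatory argument is from \cite{JKM}. There the stationary process is an explicit urn, which leads to Gumbel fluctuations and to negative correlations on the complete graph. Here the stationary law is unknown, and we only compare it with itself on different domains.

Part (b) of Proposition~\ref{prop:purg} is an approximate form of the superadditivity that Forien proved exactly for $d=1$, and it uses forced walks as he does \cite{Forien}. Summing over the fluxes between blocks goes back to \cite{BGH}. Russo formulas for ARW were developed by Taggi \cite{Taggi}. Bounding a pivotal sum by the square root of the number of variables is the idea of \cite{CCFS}, which was applied to pinned interfaces in \cite{NF}.

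Besides exact sampling and standard random walk estimates \cite{LawlerLimic}, we use one external result, the exponential fixation time at high density from \cite{AFG}. We do not use the density conjecture.

\subsection{Further questions}
We expect that $f$ is affine for $\theta\le0$ and differentiable at $0$, with the singularity in a higher derivative. Our argument by contradiction does not identify the type of the singularity. We also expect Theorem~\ref{thm:main} to hold for $d=1$. There Proposition~\ref{prop:left} applies, but the exponents in the proof of Proposition~\ref{prop:right} are borderline.

\subsection{Organization}
Section~\ref{sec:purg} proves Proposition~\ref{prop:purg}, and Section~\ref{sec:setup} collects the tools for the two main arguments. Sections~\ref{sec:left} and~\ref{sec:right} prove Propositions~\ref{prop:left} and~\ref{prop:right}. Section~\ref{sec:thms} deduces the theorems.

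\section{Proof of Proposition~\ref{prop:purg}}\label{sec:purg}

Throughout the paper $n:=L^d$.

\subsection{The site-wise construction}
We use the usual construction \cite{Rolla}, with consecutive sleep instructions merged. Each site $x$ carries uniformly chosen neighbors $\xi_x(j)$ for $j\ge1$ and Bernoulli$(p)$ variables $\sigma_x(j)$ for $j\ge0$, all independent. The $j$th jump from $x$ goes to $\xi_x(j)$. A lone particle at $x$ falls asleep between jumps $j$ and $j+1$ exactly when $\sigma_x(j)=1$. A particle that is initially asleep at $x$ is encoded by setting $\sigma_x(0)=1$.

An \emph{odometer} $u\colon U\to\N$ records numbers of jumps. It \emph{stabilizes} $\zeta\colon U\to\Z$ if
\begin{equation}\label{eq:stable}
\zeta(x)-u(x)+\sum_{y\in U}\#\{j\le u(y):\xi_y(j)=x\}\le\sigma_x(u(x))\quad\text{for all }x\in U.
\end{equation}
A jump from $x$ is \emph{legal} if \eqref{eq:stable} fails at $x$ for the current odometer. The \emph{least action principle} says that no legal sequence exceeds a stabilizing odometer $u$. Indeed, just before the first jump that would exceed $u$, the site concerned has received no more particles than under $u$, so the jump is not legal. This argument allows negative values of $\zeta$.

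Hence every maximal legal sequence ends at the least stabilizing odometer, which is the odometer of ARW. It minimizes the number of particles that exit $U$, and this number is nonincreasing in each $\sigma_x(j)$. When we choose jumps using only the instructions read so far, the unread instructions are fresh at every stopping time.

A \emph{forced walk} moves one particle along the jump instructions and ignores the $\sigma_x(j)$. Forcing all particles out of $U$, one at a time, gives a stabilizing odometer. So the total number of jumps $\|u\|$ is dominated by a sum of exit times of independent random walks, one for each particle. In particular, if $U\subset\Lambda_L$ and there are at most $2n$ particles, then
\begin{equation}\label{eq:poly}
\P(\|u\|>L^{C})\le e^{-3n}.
\end{equation}

We use two facts from \cite{LL}. Any configuration with at least one active particle at each site of $U$ stabilizes to a sample of $\pi_U$. Also, $\pi_U$ is invariant under adding an active particle at any fixed site and stabilizing.

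\subsection{Proof of (a)}
Stabilize $\one_V$ in $V$, with odometer $u$. Let $b(x)$ be the number of jumps from $\Gamma$ to $x\in U$. Then $u|_U$ is the least odometer that stabilizes $\one_U+b$ in $U$. Otherwise we could lower $u$ on $U$ and still satisfy \eqref{eq:stable} on all of $V$. So $\eta_V|_U$ is the stabilization of $\one_U+b$ in $U$.

For each deterministic $b\ge0$, this stabilization has law $\pi_U$. The vector $b$ is supported on at most $2d|\Gamma|$ sites, so it has at most $L^{C|\Gamma|}$ values with entries at most $L^C$. We sum over these values and bound the contribution of $\Gamma$ by a factor $e^{|\Gamma|}$. By \eqref{eq:poly}, the remaining values contribute at most $e^{n}e^{-3n}\le\E\, e^{\ip{\phi}{\eta_U}}$. \qed

\subsection{Proof of (b)}
When $\one_U$ is stabilized in $U$, let $\alpha(x)$ be the number of particles that exit to $x\in\Gamma$. There are at most $(n+1)^{|\Gamma|}$ possible vectors. Fix one of them, $a$.

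Start from $\one_V$ and force $1+a(x)$ walks from each $x\in\Gamma$ until they leave $V$. This leaves the signed configuration $\one_U-a$. Now stabilize $\one_U$ in $U$ with the unread instructions. If the exit vector is $a$, then the combined odometer stabilizes $\one_V$ in $V$ and leaves exactly the particles that sleep in $U$. By least action, ARW in $V$ leaves at least as many. Thus $\E\, e^{\theta S_V}\ge\E[e^{\theta S_U};\alpha=a]$. Summing over $a$ finishes the proof. \qed

\section{Setup for Propositions~\ref{prop:left} and~\ref{prop:right}}\label{sec:setup}

\subsection{Blocks}
For $2\le r\le\sqrt L$, an \emph{$r$-block} is a translate of $\Lambda_r$ by an element of $r\Z^d$ that lies in $\Lambda_L$. Distinct blocks are not adjacent, and at most $Cn/r$ sites lie in no block. If $U$ is the union of the blocks, then $\pi_U$ is a product over the blocks. So if $V\subset\Lambda_L$ contains all $r$-blocks $W$ and $\theta_W\in[-1,1]$, then Proposition~\ref{prop:purg}(a) gives
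\begin{equation}\label{eq:blockmgf}
\log\E\exp\Big(\sum_W\theta_W\,\eta_V(W)\Big)\le r^d\sum_Wf_r(\theta_W)+Cn\frac{\log L}{r}.
\end{equation}

\begin{lemma}\label{lem:limit}
The functions $f_L$ converge uniformly on $[-1,1]$ to a convex function $f$. For $\theta\in[0,1]$ we have $|f_L(\theta)-f(\theta)|\le C(\log L)/L$.
\end{lemma}

\begin{proof}
Let $r^2\le L\le r^4$. By \eqref{eq:blockmgf}, $f_L\le f_r+C(\log r)/r$ on $[-1,1]$. Proposition~\ref{prop:purg}(b) gives $f_L\ge f_r-C(\log r)/r$ on $[0,1]$. Chaining along $r,r^2,r^4,\dots$ extends both bounds to all $L\ge r^2$. The first bound implies convergence, which is uniform because the $f_L$ are $1$-Lipschitz. The two bounds together give the rate.
\end{proof}

We measure the distance of a configuration from a flat profile of density $\alpha\in[0,1]$ by
\[
D_r(\zeta,\alpha):=\sum_W|\zeta(W)-\alpha r^d|.
\]
On a cube of side at most $r$, the $\ell^1$ distance from a function to its average is at most $Cr$ times the $\ell^1$ norm of its gradient. Hence, for $v$ supported in $\Lambda_L$ and $\zeta$ with values in $\{0,1,2\}$,
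\begin{equation}\label{eq:test}
|\ip v\zeta-\alpha\,\Sigma v|\le\|v\|_\infty\big(D_r(\zeta,\alpha)+Cn/r\big)+Cr\|\nabla v\|.
\end{equation}

\subsection{A gradient estimate}
Let $\A v(x)$ be the average of $v$ over the neighbors of $x$.

\begin{lemma}\label{lem:grad}
Suppose that $v$ is finitely supported and
\[
v-\A v=g+\sum_{y\sim z}\Xi(y,z)(\delta_z-\delta_y),
\]
where the sum is over ordered pairs. Then for every integer $k\ge1$,
\[
\|\nabla v\|\le C\big(k\|g\|+\sqrt k\,\|\Xi\|+\|v\|/\sqrt k\big).
\]
\end{lemma}

\begin{proof}
Let $Q=(\mathrm{Id}+\A)/2$, so that $v=Q^kv+\frac12\sum_{j<k}Q^j(v-\A v)$. The lazy walk satisfies $\|Q^j(\delta_z-\delta_y)\|\le C/\sqrt{j+1}$ for $y\sim z$. Thus $\|\nabla Q^kv\|\le C\|v\|/\sqrt k$. The remaining sum has norm at most $k\|g\|+C\sqrt k\,\|\Xi\|$, and $\|\nabla w\|\le C\|w\|$ for every $w$.
\end{proof}

\subsection{A martingale}
Let $a\colon\Z^d\to(0,\infty)$ equal $1$ outside $U$. Stabilize a configuration in $U$ one move at a time, and let $\zeta_t$ and $u_t$ be the configuration and odometer after $t$ moves. A jump from $y$ replaces the factor $a(y)$ in $\prod_xa(x)^{\zeta_t(x)}$ by a factor with mean $\A a(y)$. Therefore
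\begin{equation}\label{eq:mart}
\exp\big(\ip{\log a}{\zeta_t}+\ip{\log(a/\A a)}{u_t}\big)
\end{equation}
is a positive martingale.

\section{Proof of Proposition~\ref{prop:left}}\label{sec:left}

Suppose that $f$ is analytic at $0$ and not affine near $0$. Let $\rho:=f'(0)$. By convexity, $f(\theta)-\rho\theta\sim b\theta^k$ for some $b>0$ and some even $k\ge2$. For $\theta>0$ set
\[
\delta:=\rho-f'(-\theta),\qquad I:=-f(-\theta)-\theta(\rho-\delta).
\]
As $\theta\to0$ we have $\theta\delta\sim bk\theta^k$ and $I\sim b(k-1)\theta^k$. So for all small $\theta$,
\begin{equation}\label{eq:I}
0<\theta\delta/3\le I\le\theta\delta,\qquad f(\pm\theta)\mp\rho\theta\le\theta\delta.
\end{equation}
We will choose constants $\alpha$ and $s$ depending only on $d$, then fix a small $\theta$, and finally let $L\to\infty$.

Work in $V=\Lambda_L$ with $r$-blocks, where $r:=\lceil\log^2L\rceil$. There are $o(n)$ blocks, so there are $e^{o(n)}$ families of blocks. By \eqref{eq:blockmgf} and Lemma~\ref{lem:limit}, uniformly over $\theta_W\in[-1,1]$,
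\begin{equation}\label{eq:mgf}
\log\E\exp\Big(\sum_W\theta_W\,\eta_V(W)\Big)\le r^d\sum_Wf(\theta_W)+o(n).
\end{equation}

\subsection{Lower bound}
Tilt $\pi_V$ by $e^{-\theta S_V}$. Apply \eqref{eq:mgf} with $\theta_W=-\theta\pm t$ and sum over the signs. This shows that, for small fixed $t>0$, the tilted expectation of $e^{tD_r(\eta_V,\rho-\delta)}$ is at most $e^{Ct^2n+o(n)}$. Hence there are $\gamma_L\to0$ such that
\[
\mathcal E:=\{D_r(\eta_V,\rho-\delta)\le\gamma_Ln\}
\]
has tilted probability tending to $1$. On $\mathcal E$ we have $S_V=(\rho-\delta)n+o(n)$. Undoing the tilt gives
\begin{equation}\label{eq:lower}
\P(\mathcal E)=e^{-In+o(n)}.
\end{equation}
We will contradict this by proving a smaller upper bound.

\subsection{A stopping time}
Sample $\eta'\sim\pi_V$ and add active particles at $\lceil10\delta r^d\rceil$ fixed sites of each block. Call the result $\zeta_0$, and stabilize it through configurations $\zeta_t$ in any adapted legal order. The final configuration has law $\pi_V$, and we take it to be $\eta_V$.

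Let $\mathcal G:=\{D_r(\eta',\rho)\le4\delta n\}$. Using \eqref{eq:mgf} with $\theta_W=\pm\theta$, and then \eqref{eq:I}, we get
\begin{equation}\label{eq:G}
\P(\mathcal G^c)\le e^{-3\theta\delta n+o(n)}\le e^{-3In+o(n)}.
\end{equation}

Let $\mathcal B$ be the family of unions of half of the blocks, rounded down. For $B\in\mathcal B$, let $h_B(x)$ be the probability that a random walk from $x$ hits $B$ before leaving $V$. The function $h_B-\A h_B$ is nonnegative on $V$ and vanishes on $V\setminus B$. Its sum over $V$ is the flux through the boundary, so
\begin{equation}\label{eq:cap}
\sum_{x\in V}(h_B-\A h_B)(x)\le CL^{d-1}.
\end{equation}
Lemma~\ref{lem:grad} with $k=\lceil L^{2/3}\rceil$ now gives $\|\nabla h_B\|\le CnL^{-1/3}$. So the last term of \eqref{eq:test} is $o(n)$ for $h_B$ and for any Lipschitz function of $h_B$ that vanishes at $0$.

We also claim that, for some $c_0=c_0(d)\in(0,1/2)$ and all large $L$,
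\begin{equation}\label{eq:gain}
\Sigma h_B\ge(1/2+c_0)n\quad\text{for all }B\in\mathcal B.
\end{equation}
Take a concentric cube $V'$ with about $0.9n$ sites. Both $V'\cap B$ and $V'\setminus B$ have at least $0.3n$ sites. A walk from $x\in V'$ is at a given $y\in V'$ at time $L^2$ or $L^2+1$, without having left $V$, with probability at least $c/n$. Thus $h_B\ge0.3c$ on $V'$. Since $h_B=1$ on $B$ and $|B|=n/2-o(n)$, the claim follows.

Set $\alpha:=c_0/4$ and $\delta':=(1-\alpha)\delta$. Define
\[
T:=\inf\{t:\ip{h_B}{\zeta_t}\le(\rho-\delta')\,\Sigma h_B\text{ for some }B\in\mathcal B\}.
\]
By \eqref{eq:test}, for large $L$ we have $T<\infty$ on $\mathcal E$. On $\mathcal G$ we have $T>0$, because the added particles contribute $10\delta\,\Sigma h_B-o(n)\ge5\delta n-o(n)$.

For each $B$, the process $\ip{h_B}{\zeta_t}$ is a nonnegative supermartingale. Once it is below a level in $[0,n]$, Markov's inequality shows that it ends at most $1$ above that level with probability at least $1/(n+1)$. So
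\[
\P(T<\infty)\le e^{o(n)}\max_B\P\big(\ip{h_B}{\eta_V}\le(\rho-\delta')\,\Sigma h_B+1\big).
\]
Apply \eqref{eq:mgf} with $\theta_W$ equal to $-\theta$ times the average of $h_B$ on $W$. Convexity gives $f(-\theta t)\le tf(-\theta)$ for $t\in[0,1]$. Chernoff's bound, followed by \eqref{eq:I} and \eqref{eq:gain}, yields
\begin{equation}\label{eq:T}
\P(T<\infty)\le\max_Be^{-(I-\alpha\theta\delta)\Sigma h_B+o(n)}\le e^{-(1/2+c_0/4)In+o(n)}.
\end{equation}

Call a block \emph{busy} if one of its sites makes more than $\sqrt L$ jumps after time $T$. Otherwise call it \emph{quiet}.

\subsection{Busy blocks}
We first show that a busy block is resampled.

\begin{lemma}\label{lem:regen}
Let $\zeta$ be any configuration of active and sleeping particles in $\Lambda_r$. Let $u$ be its odometer and $S$ the number of particles left after stabilization in $\Lambda_r$. For large $L$,
\[
\E\big[e^{-\theta S};\max u>\sqrt L\big]\le2\,\E\, e^{-\theta S_r}.
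\]
\end{lemma}

\begin{proof}
Since $\E\, e^{-\theta S_r}\ge e^{-r^d}$, we may discard events of probability at most $e^{-L^{1/5}}$. If $\zeta$ has at most $L^{1/4}$ particles, then $\{\max u>\sqrt L\}$ is such an event, because some forced walk must take more than $L^{1/4}$ steps to leave $\Lambda_r$.

Suppose there are more particles. While some site holds at least two, move one of them until it lands on an empty site or exits. These moves are legal, and there are at least $L^{1/4}-r^d$ such walks. Call a site \emph{filled} once it holds an active particle. Filled sites stay filled.

A random walk from any site of $\Lambda_r$ hits any other before exiting with probability at least $r^{-C}$. This is because, after $Cr^2\log r$ steps, the kernel of the killed lazy walk is dominated by its ground state $\prod_i\sin(\pi x_i/r)$. So, as long as an unfilled site remains, each walk fills a new site with probability at least $r^{-C}$. All sites therefore become filled except with probability $e^{-L^{1/5}}$. From then on the configuration stabilizes to a sample of $\pi_{\Lambda_r}$.
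\end{proof}

Condition on the history up to $T<\infty$, and use the sites outside the blocks as purgatory. Let $b$ count the particles that they send into the blocks after time $T$. As in the proof of Proposition~\ref{prop:purg}(a), the rest of the stabilization in a block $W$ is the stabilization of $(\zeta_T+b)|_W$ in $W$. For fixed $b$ these are independent. By \eqref{eq:poly}, we need only consider $L^{Cn/r}=e^{o(n)}$ values of $b$.

Fix $b$ and a family of half of the blocks, rounded up. On $\mathcal E$, these blocks end with $(\rho-\delta)n/2+o(n)$ particles. By Lemma~\ref{lem:regen} and Markov's inequality, the probability that this happens and that they are all busy is at most
\[
\exp\big(\theta(\rho-\delta)n/2+f(-\theta)n/2+o(n)\big)=e^{-In/2+o(n)}.
\]
Summing over $b$ and the family, and using \eqref{eq:T}, we obtain
\begin{equation}\label{eq:busy}
\P(\mathcal E,\text{ at least half of the blocks are busy})\le e^{-(1+c_0/4)In+o(n)}.
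\end{equation}

\subsection{Quiet blocks}
If fewer than half of the blocks are busy, then some $B\in\mathcal B$ consists of quiet blocks. Fix $B$ and write $h=h_B$. Set $s:=\alpha/480$ and $A:=s/(1-s)$, and for $t\in[0,1]$ define
\[
\psi(t):=-\log(1-st),\qquad g(t):=At-\psi(t).
\]
Then $g(0)=0$, $0\le g'\le4s^2$, and $g''\le-s^2$. So $e^g$ is increasing and concave, and $e^{g(h)}$ is superharmonic in $V$.

Let $\beta:=\alpha s\delta n/8$. By \eqref{eq:mart} with $a=e^{g(h)}$ and the maximal inequality, except with probability $e^{-\beta}$ we have
\[
\ip{g(h)}{\zeta_t}\le\ip{g(h)}{\zeta_0}+\beta\quad\text{for all }t.
\]
Assume this, together with $\mathcal G\cap\mathcal E$. By \eqref{eq:test},
\[
\ip{g(h)}{\zeta_0}\le\rho\,\Sigma g(h)+56s^2\delta n+o(n).
\]
Since $0<T<\infty$ and one move changes $\ip h{\zeta_t}$ by at most $1$, we also have $\ip h{\zeta_T}\ge(\rho-\delta')\,\Sigma h-1$. Now use $\psi(h)=Ah-g(h)$ and $\Sigma g(h)\le4s^2n$ to get
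\[
\ip{\psi(h)}{\zeta_T}\ge(\rho-\delta')\,\Sigma\psi(h)-60s^2\delta n-\beta-o(n).
\]
On the other hand, $\ip{\psi(h)}{\eta_V}=(\rho-\delta)\,\Sigma\psi(h)+o(n)$ on $\mathcal E$. As $\Sigma\psi(h)\ge sn/2$ and $60s^2\delta n=\beta$, it follows that
\begin{equation}\label{eq:drop}
\ip{\psi(h)}{\zeta_T}-\ip{\psi(h)}{\eta_V}\ge4\beta-2\beta-o(n)=2\beta-o(n).
\end{equation}

Finally, apply \eqref{eq:mart} from time $T$ onward with $a=1-sh=e^{-\psi(h)}$. On $V$ we have
\[
0\le\log(\A a/a)\le2s(h-\A h),
\]
and the right side vanishes off $B$. If all blocks of $B$ are quiet, then by \eqref{eq:cap} the odometer term in \eqref{eq:mart} is $O(L^{1/2}L^{d-1})=o(n)$. So \eqref{eq:drop} forces the martingale to grow by a factor $e^{2\beta-o(n)}$, which has probability at most $e^{-2\beta+o(n)}$.

Choose $\theta\le\alpha s/16$, so that $\beta\ge2In$ by \eqref{eq:I}. Summing over $B$ gives
\[
\P(\mathcal G\cap\mathcal E,\text{ fewer than half of the blocks are busy})\le e^{-2In+o(n)}.
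\]
Together with \eqref{eq:G} and \eqref{eq:busy}, this contradicts \eqref{eq:lower}. \qed

\section{Proof of Proposition~\ref{prop:right}}\label{sec:right}

Let $d\ge2$. Suppose that for some $\theta\in(0,1/2]$ we have $f(t)=\rho t$ for all $t\in[0,2\theta]$. In this section, constants may depend on $\theta$ and $\rho$.

\subsection{The slope is less than one}
We use the following result of Asselah, Forien, and Gaudilli\`ere \cite{AFG}, which builds on \cite{FG} and underlies their proof that the critical density is below one. For every $d\ge2$ and $\lambda$, there are $\mu<1$ and $c>0$ such that ARW on the torus $(\Z/L\Z)^d$, started from i.i.d.\ Poisson$(\mu)$ active particles, takes time at least $e^{cn}$ to fixate with probability tending to $1$.

\begin{lemma}\label{lem:rho}
We have $\rho<1$.
\end{lemma}

\begin{proof}
Suppose $\rho=1$ and fix $\mu'\in(\mu,1)$. Then $\P(S_L\ge\mu'n)\ge e^{-o(n)}$. View $\Lambda_L$ as a subset of the torus, and use its complement $\Gamma$ as purgatory. There are $e^{o(n)}$ possible exit vectors on $\Gamma$. By \eqref{eq:poly} and pigeonholing, there is a vector $a$ with the following property. With probability at least $e^{-o(n)}$, stabilizing $\one_{\Lambda_L}$ in $\Lambda_L$ takes at most $L^C$ jumps, has exit vector $a$, and leaves at least $\mu'n$ particles. In particular, the signed configuration $\zeta^*:=\one_{\Lambda_L}-a$ has total mass at least $\mu'n$.

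Let $\zeta$ be any configuration on the torus with at most $\mu'n$ particles. Pair each unit of $(\zeta-\zeta^*)^+$ with a distinct unit of $(\zeta-\zeta^*)^-$, and force a walk from the first site to the second. With probability at least $1/2$ this takes at most $L^C$ jumps, and the result is at most $\zeta^*$. Now apply the odometer that stabilizes $\one_{\Lambda_L}$ in $\Lambda_L$ with the unread instructions. If its exit vector is $a$, then the combined odometer stabilizes $\zeta$ on the torus.

By least action, every such $\zeta$ stabilizes within $L^C$ jumps with probability at least $e^{-o(n)}$. By the Markov property, fixation takes $e^{o(n)}$ jumps, and hence time $e^{o(n)}$, with probability tending to $1$. This contradicts \cite{AFG}.
\end{proof}

\subsection{A tilted measure}
Let $R\to\infty$ along powers of $2^{64}$, and set
\[
L:=R^d,\qquad U:=\Lambda_L\setminus R\Z^d,\qquad\tau:=L\log L.
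\]
The purgatory set $\Lambda_L\cap R\Z^d$ has at most $n/L$ sites. Proposition~\ref{prop:purg} and Lemma~\ref{lem:limit} therefore give
\begin{equation}\label{eq:FU}
F(t):=\log\E\, e^{tS_U}=\rho tn+O\big(n(\log L)/L\big)\quad\text{for }t\in[0,2\theta].
\end{equation}

Stabilize $\one_U$ in $U$, with odometer $u$ and final configuration $\eta$. Let $\P^*$ be the law of the instructions tilted by $e^{\theta S_U}$. By convexity and \eqref{eq:FU}, its relative entropy with respect to $\P$ is
\[
\mathcal H:=\theta F'(\theta)-F(\theta)\le F(2\theta)-2F(\theta)\le Cn(\log L)/L.
\]
Also $\E^*S_U=F'(\theta)\ge F(\theta)/\theta\ge\rho n-Cn(\log L)/L$. We repeatedly use the entropy inequality
\begin{equation}\label{eq:ent}
\E^*Y\le\mathcal H+\log\E\, e^Y.
\end{equation}

Let $r$ be $R^{1/4}$ or $R^{1/64}$. Since $r$ divides $R$, every $r$-block lies in $U$. Apply \eqref{eq:blockmgf} with $\theta_W\in\{0,\theta\}$, use Lemma~\ref{lem:limit}, and sum over the choices. This gives
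\[
\log\E\exp\Big(\theta\sum_W(\eta(W)-\rho r^d)^+\Big)\le Cn(\log L)/r.
\]
By \eqref{eq:ent}, the positive parts have total $\P^*$-expectation at most $Cn(\log L)/r$. The lower bound on $\E^*S_U$ then controls the negative parts, so
\begin{equation}\label{eq:D}
\E^*D_r(\eta,\rho)\le Cn(\log L)/r.
\end{equation}

\subsection{The odometer is predictable}
Let $G$ be the Green operator of $U$, so that $Gv-\A Gv=v$ on $U$ and $Gv=0$ off $U$. The expected hitting time of $R\Z^d$ from any site is at most $CR^d\log R$, which is where we use $d\ge2$. Thus $G\one_U\le C\tau$. Define the deterministic function $m:=(1-\rho)G\one_U$.

\begin{lemma}\label{lem:odom}
We have $\E^*\|u-m\|\le C\tau nR^{-1/4}\log L$.
\end{lemma}

\begin{proof}
The exit time from $U$ has an exponential moment at scale $\tau$, uniformly in the starting point. Comparison with forced walks gives $\E\, e^{c\|u\|/\tau}\le e^n$. By \eqref{eq:ent},
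\begin{equation}\label{eq:u1}
\E^*\|u\|\le C\tau n.
\end{equation}

\emph{Step 1: gradients.} For $y\in U$ and $z\sim y$, let
\[
\Xi_j(y,z):=\#\{i\le j:\xi_y(i)=z\}-j/(2d),\qquad\Xi(y,z):=\Xi_{u(y)}(y,z).
\]
By Hoeffding's lemma and the maximal inequality, the variables
\[
K(y,z):=\sup_{j\ge0}\big(|\Xi_j(y,z)|/\sqrt\tau-j/\tau\big)
\]
satisfy $\P(K(y,z)>t)\le2e^{-t}$. They are independent for different $y$, so \eqref{eq:ent} gives $\E^*\|K\|\le Cn$. With \eqref{eq:u1}, this yields $\E^*\|\Xi\|\le C\sqrt\tau\,n$.

Let $\omega$ be the final configuration on $\Z^d$ when exiting particles are left where they land. Conservation of mass reads
\[
u-\A u=\one_U-\omega+\sum_{y\sim z}\Xi(y,z)(\delta_z-\delta_y).
\]
Lemma~\ref{lem:grad} with $k=\lceil\sqrt\tau\rceil$ gives $\E^*\|\nabla u\|\le C\tau^{3/4}n$. For $|v|\le\one_U$, the function $Gv-\A Gv$ has norm at most $2n$, so the same lemma gives $\|\nabla Gv\|\le C\tau^{3/4}n$. In particular, this bound holds for $m$.

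\emph{Step 2: averages.} Let $r:=R^{1/4}$, and partition $\Z^d$ into the translates of $\{0,\dots,r-1\}^d$ by $r\Z^d$. Let $\mathcal V$ be the set of functions on $U$ that equal a constant $\pm1$ on each such cube. Then $|\mathcal V|\le2^{n/r^d}$, and
\begin{equation}\label{eq:split}
\|u-m\|\le\max_{v\in\mathcal V}\ip v{u-m}+Cr(\|\nabla u\|+\|\nabla m\|).
\end{equation}
For $v\in\mathcal V$, apply \eqref{eq:mart} with $a=1+Gv/(r\tau)=1+O(1/r)$. On $U$,
\[
\log a=\frac{Gv}{r\tau}+O(r^{-2}),\qquad\log\frac a{\A a}=\frac v{r\tau}+O\Big(\frac1{r^2\tau}\Big).
\]
Since $\ip vm=(1-\rho)\,\Sigma Gv$, we obtain $\E\, e^{Y_v}\le1$ for
\[
Y_v:=\frac{\ip v{u-m}+\ip{Gv}\eta-\rho\,\Sigma Gv}{r\tau}-\frac C{r^2}\Big(n+\frac{\|u\|}\tau\Big).
\]
By \eqref{eq:ent}, $\E^*\max_vY_v\le\mathcal H+n/r^d\le Cn/r^2$. By \eqref{eq:test}, \eqref{eq:D}, and Step 1,
\[
\E^*\max_v|\ip{Gv}\eta-\rho\,\Sigma Gv|\le C\tau n\Big(\frac{\log L}r+\frac r{\tau^{1/4}}\Big).
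\]
Combining these with \eqref{eq:u1} and \eqref{eq:split} bounds $\E^*\|u-m\|$ by the same expression. Finally $r\tau^{-1/4}\le R^{-1/4}$, because $\tau\ge R^2$.
\end{proof}

\subsection{Upper bound on the excess of sleep instructions}
Let $H:=\tau R^{-1/8}$ and define
\[
X:=\sum_{x\in U}\ \sum_{j\ge0:\,|j-m(x)|\le H}(\sigma_x(j)-p).
\]
Under $\P$ this is a sum of at most $3Hn$ independent centered variables, so $\log\E\, e^{tX}\le Hnt^2$. Apply \eqref{eq:ent} to $tX$ and optimize over $t>0$ to get
\begin{equation}\label{eq:Xup}
\E^*X\le C\sqrt{Hn\mathcal H}\le CnR^{-1/16}\log L.
\end{equation}

\subsection{Lower bound on the excess of sleep instructions}
For a stable configuration $\eta$ and $y\in U$, let $N$ be the number of particles that exit when we add an active particle at $y$ and stabilize with fresh instructions. For $y\notin U$, set $N=1$. Define
\[
w_\eta(y):=\E[1-e^{-\theta N}]\in[0,1].
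\]
The addition changes the particle count by $1-N$ and preserves $\pi_U$. Hence
\begin{equation}\label{eq:w}
\E^*w_\eta(y)=1-e^{-\theta}\quad\text{for all }y\in U.
\end{equation}
A particle added at an empty site $z$ falls asleep there at once with probability $p$. So invariance also gives
\begin{equation}\label{eq:insert}
\pi_U(\eta+\delta_z)\ge p\,\pi_U(\eta)\quad\text{whenever }\eta(z)=0.
\end{equation}
The same inequality holds for the law of $\eta$ under $\P^*$.

Let $S^{z,j}$ be the number of particles left when $\sigma_z(j)$ is replaced by $0$. Then $S^{z,j}\le S_U$, and conditioning on the other instructions gives
\[
\E\big[(\sigma_z(j)-p)e^{\theta S_U}\big]=(1-p)\,\E\big[\sigma_z(j)\big(e^{\theta S_U}-e^{\theta S^{z,j}}\big)\big].
\]
We keep only the event $\{u(z)=j,\ \eta(z)=1\}$, on which $\sigma_z(j)=1$. On this event, the original legal sequence remains legal after the replacement. The particle at $z$ then jumps to a uniform neighbor, and the stabilization continues with fresh instructions. Summing over $z$ and $j$ gives
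\[
\E^*X\ge(1-p)\,\E^*\sum_{z:\,\eta(z)=1}\one\{|u(z)-m(z)|\le H\}\,\A w_{\eta-\delta_z}(z).
\]
By Lemma~\ref{lem:odom}, dropping the indicator costs at most $CnR^{-1/8}\log L$. Then \eqref{eq:insert} yields
\begin{equation}\label{eq:russo}
\E^*X\ge p(1-p)\,\E^*\sum_{z\in U:\,\eta(z)=0}\A w_\eta(z)-CnR^{-1/8}\log L.
\end{equation}

It remains to compare the sum in \eqref{eq:russo} with \eqref{eq:w}. Write $w=w_\eta$. At an empty site, $w=(1-p)\A w$. At an occupied site, $w\ge\A w$. Indeed, the added particle jumps to a uniform neighbor and leaves the original particle awake, which can only increase the number of exits.

Let $(Z_j)$ be a simple random walk. Iterating the last inequality gives, for each $z$ and $j\ge1$,
\[
\A w(z)\ge\E_z[w(Z_j);\ Z_1,\dots,Z_j\text{ are occupied}].
\]
Let $k:=R^{1/32}$. Let $\chi(x)$ be the probability that a walk from $x$ reaches an empty site of $U$ within $k$ steps and without leaving $U$. We sum the last display over empty $z\in U$ and $j\le k$, and reverse the paths. Adding the terms for empty $x$, where $\chi(x)=1$, we find
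\begin{equation}\label{eq:rev}
\sum_{x\in U}w(x)\chi(x)\le(k+1)\sum_{z\in U:\,\eta(z)=0}\A w(z).
\end{equation}

Now take $r:=R^{1/64}=\sqrt k$. Call $x$ \emph{good} if it is at distance more than $k$ from $U^c$ and lies in an $r$-block in which a fraction at least $(1-\rho)/2$ of the sites are empty. By Lemma~\ref{lem:rho} and the local central limit theorem, $\chi(x)\ge c$ for good $x$. By \eqref{eq:D} and $k=o(R)$, the $\P^*$-expected number of sites that are not good is $o(n)$. Since $w\le1$, it follows from \eqref{eq:w} that the left side of \eqref{eq:rev} has $\P^*$-expectation at least $cn$. Substituting into \eqref{eq:russo},
\[
\E^*X\ge cnR^{-1/32}-CnR^{-1/8}\log L.
\]
Since $\log L=d\log R$, this contradicts \eqref{eq:Xup} for large $R$. \qed

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:corr}}\label{sec:thms}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The limit exists by Lemma~\ref{lem:limit}. If it were analytic at $0$, it would be affine near $0$ by Proposition~\ref{prop:left}. This is impossible by Proposition~\ref{prop:right}.
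\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:corr}]
Suppose that (a) fails for infinitely many $L$. For these $L$, the functions $f_L$ extend holomorphically to a fixed disc around $0$. They satisfy $f_L(0)=0$ and $\operatorname{Re}f_L(\theta)\le|\theta|$. By the Borel--Carath\'eodory inequality, they are uniformly bounded on a smaller disc.

Suppose instead that (b) fails for infinitely many $L$. For these $L$, the $k$th cumulant of $S_L$ is at most $K^kk!\,n$ in absolute value for every $k$. So again the $f_L$ are holomorphic and uniformly bounded on a fixed disc.

In either case, Vitali's theorem and Lemma~\ref{lem:limit} show that $f$ is analytic at $0$. This contradicts Theorem~\ref{thm:main}.
\end{proof}

\appendix
\section{Notation}\label{sec:notation}
\begin{itemize}
\item $n=L^d$ and $\N=\{0,1,\dots\}$. The indicator of $U$ is $\one_U$, and $\delta_x=\one_{\{x\}}$.
\item Functions on a subset of $\Z^d$ are extended by zero.
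\item $\ip vw=\sum_xv(x)w(x)$, $\Sigma v=\sum_xv(x)$, and $\zeta(W)=\sum_{x\in W}\zeta(x)$.
\item $\|\cdot\|$ is the $\ell^1$ norm, and $\|\nabla v\|=\sum_{x\sim y}|v(x)-v(y)|$.
\item $\A v(x)=\frac1{2d}\sum_{y\sim x}v(y)$.
\item $c$ and $C$ are positive constants that may change from line to line and never depend on $L$. The symbols $o(\cdot)$ and $O(\cdot)$ refer to $L\to\infty$ with the other parameters fixed.
\end{itemize}

\end{document}
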